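# The generalized Nandakumar–Ramana Rao conjecture is false beyond prime powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized Nandakumar–Ramana Rao conjecture asserts that a convex body in $\mathbb R^d$ can be cut into $n$ convex pieces of equal measure on which $d-1$ prescribed continuous functions also take equal values. It is known when $d=2$ and when $n$ is a prime power. We prove that it fails for every other pair $(d,n)$, starting with six pieces in $\mathbb R^3$, and that it fails for every body and every measure. For an open dense set of bodies, the functions can be chosen invariant under congruence. The same construction shows that the necklace splitting theorem fails for non-additive valuations whenever the number of thieves is not a prime power.

## 1. Introduction

Let $\mathcal K^d$ be the space of convex bodies in $\mathbb R^d$ (compact convex sets with nonempty interior) with the Hausdorff metric. A *convex $n$-partition* of $K\in\mathcal K^d$ is a tuple $(P_1,\dots,P_n)$ of convex bodies with disjoint interiors and union $K$. A tuple *equalizes* a function $\varphi$ if $\varphi(P_1)=\dots=\varphi(P_n)$. A *mass* on $K$ is an absolutely continuous probability measure concentrated on $K$. Every mass is a continuous function on $\mathcal K^d$. Throughout, $n\ge2$.

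Nandakumar and Ramana Rao [NR] conjectured that every plane convex body has a convex $n$-partition into pieces of equal area and equal perimeter. Kupavskii, Pach and Tardos [KPT] begin their paper on a tiling variant of this question by recalling that it was open whenever $n$ is not a prime power. The planar conjecture was later proved by Akopyan, Avvakumov and Karasev [AAK]. Its general form has remained open; see [BS, Conjecture 1.2] and [BLZ, §8.1].

**Conjecture (generalized Nandakumar–Ramana Rao).** *Let $K\in\mathcal K^d$, let $\mu$ be a mass on $K$, and let $\varphi_1,\dots,\varphi_{d-1}:\mathcal K^d\to\mathbb R$ be continuous. For every $n$, some convex $n$-partition of $K$ equalizes $\mu,\varphi_1,\dots,\varphi_{d-1}$.*

The partition is often required to extend to a convex partition of $\mathbb R^d$. Our counterexamples exclude all convex partitions of $K$, so they apply to both formulations.

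### Previous results

The conjecture is known in the following cases.

* The number $n$ is a prime power: Karasev, Hubard and Aronov [KHA], and Blagojević and Ziegler [BZ].
* All the $\varphi_j$ are masses: Soberón [So], and independently [KHA].
* All but one of the $\varphi_j$ are masses: [AAK]. This includes $d=2$. The authors also explain the difficulty of extending their method to volume and two arbitrary functions in $\mathbb R^3$.

When $n$ is not a prime power, the Borsuk–Ulam statements behind the standard proofs are false [BZ, BS]. This does not give a counterexample, for two reasons. Those statements concern special families of partitions. Moreover, an equivariant map assigns to each piece a value that depends on the whole partition, whereas the conjecture concerns functions of a single piece.

### New results

**Theorem 1.** *Let $d\ge3$, and suppose that $n$ is not a prime power. For every $K\in\mathcal K^d$ and every mass $\mu$ on $K$, there are $d-3$ further masses on $K$ and two continuous functions $\mathcal K^d\to\mathbb R$ such that no convex $n$-partition of $K$ equalizes all $d$ of these quantities.*

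Together with the results above, this gives a complete classification, since a mass may be counted as a continuous function.

**Corollary.** *Let $d\ge2$ and $0\le b\le d-1$. The statement "for every convex body in $\mathbb R^d$, any $d-b$ masses on it and any $b$ continuous functions are equalized by some convex $n$-partition" holds if and only if $b\le1$ or $n$ is a prime power. In particular, the conjecture holds for $(d,n)$ if and only if $d=2$ or $n$ is a prime power.*

The original question concerns quantities, such as perimeter, that do not depend on the position of a piece. Such quantities can always be equalized for a ball or a cube, which split into congruent pieces. For a typical body they cannot.

**Theorem 2.** *Let $d\ge3$, and suppose that $n$ is not a prime power. For every $K$ in an open dense subset of $\mathcal K^d$, there are $d-1$ continuous isometry-invariant functions $\mathcal K^d\to\mathbb R$ that are not simultaneously equalized by any convex $n$-partition of $K$ into pieces of equal volume.*

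Our method also applies to necklaces. A *valuation* is a real function on the measurable subsets of a compact interval that vanishes on $\emptyset$ and is continuous for the distance $|P\triangle P'|$, where $|\cdot|$ denotes length. Alon [Al] proved that $m$ absolutely continuous measures can be equalized among $n$ thieves by making at most $m(n-1)$ cuts and distributing the resulting intervals.

Additivity is unnecessary when $n$ is prime [FHSZ], when $n$ is a prime power (by the proof in [JPZ], as observed in [DF]), and when $m=1$ [AK2]. The general case is stated as open in [DF]. We settle all remaining cases in the negative.

**Theorem 3.** *Let $m\ge2$, and suppose that $n$ is not a prime power. There are $m$ valuations, of which $m-2$ are measures, that are not simultaneously equalized by any division among $n$ thieves with at most $m(n-1)$ cuts. If $m\ge3$, all the valuations can be chosen monotone.*

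### Method

We start with an additive function $c$, with values in $\mathbb C$, whose values on the pieces of a partition sum to zero. We compose it with a homogeneous map $h$ that is topologically the squaring map. The partitions equalizing $h\circ c$ are the same as those equalizing $c$, but $h$ is chosen so that they now count with degree zero.

We then remove these solutions by a small perturbation. After perturbing the functions of $n-1$ of the pieces, the equations among those pieces define a connected Riemann surface. With finitely many exceptions, a point of this surface can be recovered from the last piece alone. The last equation can therefore be made unsolvable by changing a function of that one piece.

The idea that obstructions cancel beyond prime powers goes back to Özaydin [Öz], and binomial coefficients play this role in [BZ]. Equivariant maps of degree zero were constructed from them in [AK1, AKS]. Lemma 4 below is a counterpart for maps that act on each piece separately. Our overall strategy parallels the disproof of the topological Tverberg conjecture by the $r$-fold Whitney trick and the constraint method [MW, Fr], although the construction is different. The proofs use only standard facts from topology, convexity and semialgebraic geometry.

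## 2. A system of equations without solutions

From now on, $n$ is not a prime power, so $n\ge6$. We write $\mathrm i$ for the imaginary unit and $\operatorname{wind}$ for the winding number about $0$.

### 2.1. A distorted squaring map

**Lemma 4.** *There is a semialgebraic homeomorphism $\psi:\mathbb C\to\mathbb C$, isotopic to the identity and satisfying $\psi(ru)=r\psi(u)$ for $r\ge0$, such that the loops*
$$L_k(u)=(n-k)\psi(u)+k\psi(-u),\qquad |u|=1,\quad 0\le k\le n,$$
*avoid $0$, and their winding numbers $b_k$ satisfy*
$$\sum_{k=0}^n\binom nk b_k=0. \tag{1}$$

*Proof.* The numbers $\binom nk$, $0<k<n$, have no common prime factor. Indeed, such a prime $p$ would divide $n$. If $p^e$ is the largest power of $p$ dividing $n$, then $p^e<n$ and $\binom n{p^e}\equiv n/p^e\not\equiv0\pmod p$. We can therefore choose integers $a_k$ with
$$\sum_{k=1}^{n-1}\binom nk a_k=-1.$$

For $0<k<n$ put $\rho_k=\frac12\log\frac{k}{n-k}$. These real numbers are distinct, and $\rho_{n-k}=-\rho_k$. Fix $\rho>\max|\rho_k|$. Choose a loop based at $\rho$ that avoids all the $\rho_k$ and winds $a_k$ times about $\rho_k$ for each $k$. Let $g:[0,\pi]\to\mathbb C$ traverse this loop and then the clockwise semicircle from $\rho$ to $-\rho$. Extend $g$ to $\mathbb R$ by
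$$g(\theta+\pi)=-g(\theta).$$
The resulting $2\pi$-periodic loop winds $a_k+a_{n-k}-1$ times about $\rho_k$.

Smooth $g$ by convolution and multiply its imaginary part by a small positive constant. This preserves the symmetry and the winding numbers, and achieves $|\operatorname{Im}g|<1$ and $|\operatorname{Im}g'|<1$. Define
$$\gamma(e^{\mathrm i\theta})=e^{\mathrm i\theta+g(\theta)}.$$
The loop $\gamma$ has winding number $1$, and its argument has positive derivative. For $0<k<n$ and $u=e^{\mathrm i\theta}$,
$$(n-k)\gamma(u)+k\gamma(-u)=k\,e^{\mathrm i\theta-g(\theta)}\bigl(e^{2(g(\theta)-\rho_k)}-1\bigr).$$
The entire function $(e^{2w}-1)/w$ has no zeros in the simply connected strip $|\operatorname{Im}w|<1$. Hence this loop avoids $0$ and has winding number
$$b_k=1+\operatorname{wind}(g-\rho_k)=a_k+a_{n-k}.$$
With $b_0=b_n=1$, we obtain $\sum_k\binom nk b_k=2-2=0$.

These properties of $\gamma$ persist under $C^1$-small perturbations. We may thus replace $\gamma$ by a trigonometric polynomial. Set $\psi(ru)=r\gamma(u)$ for $r\ge0$ and $|u|=1$. This is a semialgebraic homeomorphism.

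The new $\gamma$ has the form $e^{\mathrm i\theta+\tilde g(\theta)}$, with $\tilde g$ periodic and $1+\operatorname{Im}\tilde g'>0$. Replacing $\tilde g$ by $s\tilde g$, $0\le s\le1$, gives an isotopy from the identity to $\psi$. ∎

Fix this $\psi$ and put
$$h(y)=\bigl(\psi^{-1}(y)\bigr)^2.$$
Then $h(ry)=r^2h(y)$ for $r\ge0$. The fibres of $h$ are the sets $\{\psi(u),\psi(-u)\}$. Since the loops $L_k$ avoid $0$,
$$\sum_{j=1}^n y_j=0\ \text{ and }\ h(y_1)=\dots=h(y_n)\quad\Longrightarrow\quad y_1=\dots=y_n=0. \tag{2}$$

### 2.2. Removing the remaining solution

Put $N=n-1$. Let $\mathcal A$ be the finite set of pairs $\alpha=(J,J')$ of nonempty proper subsets of $\{1,\dots,N\}$. For $\alpha\in\mathcal A$ define the partial sum
$$\zeta_\alpha(y_1,\dots,y_N)=\sum_{j\in J}\operatorname{Re}y_j+\mathrm i\sum_{j\in J'}\operatorname{Im}y_j.$$
For convex partitions we will need only $J=J'=\{1\}$, for which $\zeta_\alpha=y_1$.

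**Proposition 5.** *For all $R,\eta>0$ there are continuous maps $h_1,\dots,h_N:\mathbb C\to\mathbb C$ and $h_n:\mathbb C^2\to\mathbb C$ with the following properties.*

*(a) If $|y|\le R$, then $|h_j(y)-h(y)|<\eta$ for all $j\le N$, and $|h_n(y,z)-h(y)|<\eta$ for all $z$.*

*(b) There are no $\alpha\in\mathcal A$ and $y_1,\dots,y_n\in\mathbb C$ such that $\sum_j y_j=0$ and*
$$h_1(y_1)=\dots=h_N(y_N)=h_n\bigl(y_n,\zeta_\alpha(y_1,\dots,y_N)\bigr).$$

*Proof.* We first construct maps satisfying (b), and then rescale them.

**Step 1: a connected surface.** Let
$$T=\{\tau=(v,u_1,\dots,u_N)\in\mathbb C^{N+1}: u_j^2=v-j\text{ for }j=1,\dots,N\}.$$
This is a smooth complex curve. Where all $u_j$ are nonzero, $v$ is a local coordinate. Elsewhere exactly one $u_j$ vanishes, and that $u_j$ is a local coordinate.

The map $v:T\to\mathbb C$ is a branched covering of degree $2^N$. Monodromy around $v=j$ changes the sign of $u_j$ and of no other coordinate, so the monodromy is transitive. Consequently, for $r^2>N$,
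$$T_r=\{\tau\in T:|v|\le r^2\}$$
is a compact connected oriented surface with boundary.

**Step 2: general position.** The map $\beta(y)=y/(1+|y|)$ is bounded, injective, semialgebraic and $1$-Lipschitz. For $p_j,q_j\in\mathbb C$ with $|p_j|<1$, the map
$$\Theta_j(y)=y+p_j\beta(y)+q_j$$
is therefore a homeomorphism of $\mathbb C$ at bounded distance from the identity. Put $\psi_j=\Theta_j\circ\psi$. For $\tau\in T$ define
$$y_j(\tau)=\psi_j(u_j)\quad(j\le N),\qquad y_n(\tau)=-\sum_{j\le N}y_j(\tau),$$
$$\Phi_\alpha(\tau)=\bigl(y_n(\tau),\ \zeta_\alpha(y_1(\tau),\dots,y_N(\tau))\bigr)\in\mathbb C^2.$$

We claim that the parameters can be chosen so that the set
$$\Omega=\{\tau\in T:\Phi_\alpha(\tau)=\Phi_{\alpha'}(\tau')\text{ for some }\tau'\ne\tau\text{ and }\alpha,\alpha'\in\mathcal A\}$$
is finite.

All dimensions in this step are real. The parameters $\lambda=(p_j,q_j)_{j\le N}$ range over an open semialgebraic set $\Lambda$ of dimension $4N$. Fix $\alpha,\alpha'$ and consider the semialgebraic set
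$$W=\{(\lambda,\tau,\tau')\in\Lambda\times T\times T:\tau\ne\tau',\ \Phi_\alpha(\tau)=\Phi_{\alpha'}(\tau')\}.$$
If $u_j\ne u_j'$, then $(p_j,q_j)\mapsto(\psi_j(u_j),\psi_j(u_j'))$ is given by an affine bijection of $\mathbb C^2$, because $\beta\circ\psi$ is injective. There are two kinds of pairs $(\tau,\tau')$.

* Pairs with $v\ne v'$ form a set of dimension $4$, and for them $u_j\ne u_j'$ for every $j$. The real-linear map $(\sum_j y_j,\zeta_\alpha):\mathbb C^N\to\mathbb C^2$ is onto, since $J$ and $J'$ are nonempty and proper. So the equation defining $W$ confines $\lambda$ to an affine subspace of codimension $4$.
* Pairs with $v=v'$ form a set of dimension $2$, and for them $u_j\ne u_j'$ for some $j$. So the equation $y_n(\tau)=y_n(\tau')$ confines $\lambda$ to an affine subspace of codimension $2$.

By the fibre dimension formula for semialgebraic maps [BCR, §§2.8, 9.3], we have $\dim W\le4N$. By the same formula, the fibre of $W\to\Lambda$ is finite outside a subset of $\Lambda$ of dimension less than $4N$. Since $\mathcal A$ is finite, the claim follows. Fix such parameters.

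**Step 3: the degree is zero.** Define $D:T\to\mathbb C$ by
$$D(\tau)=h(y_n(\tau))-v.$$
For $\sigma\in\{\pm1\}^N$ and $|w|^2>N$, put
$$\tau_\sigma(w)=\Bigl(w^2,\ \sigma_1w\sqrt{1-1/w^2},\ \dots,\ \sigma_Nw\sqrt{1-N/w^2}\Bigr),$$
using principal square roots. The loops $u\mapsto\tau_\sigma(ru)$, $|u|=1$, parametrize the components of $\partial T_r$ with their boundary orientations. Each component occurs exactly twice, since $\tau_{-\sigma}(w)=\tau_\sigma(-w)$.

Suppose that $\sigma$ has $k$ negative entries, and set
$$\omega(u)=\psi^{-1}\bigl(-(N-k)\psi(u)-k\psi(-u)\bigr).$$
Since $\psi$ is homogeneous and $\psi_j-\psi$ is bounded, $r^{-1}y_n(\tau_\sigma(ru))\to\psi(\omega(u))$ uniformly on $|u|=1$ as $r\to\infty$. Hence, uniformly,
$$r^{-2}D(\tau_\sigma(ru))\longrightarrow(\omega(u)-u)(\omega(u)+u). \tag{3}$$
By the definition of $\omega$,
$$\psi(\omega(u))-\psi(u)=-L_k(u),\qquad \psi(\omega(u))-\psi(-u)=-L_{k+1}(u).$$
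Thus neither factor in (3) vanishes. Applying the isotopy from the identity to $\psi$ shows that the two factors have winding numbers $b_k$ and $b_{k+1}$.

It follows that $|D(\tau)|\to\infty$ as $|v|\to\infty$. Moreover, for large $r$, the total winding number of $D$ on $\partial T_r$ is
$$\frac12\sum_{k=0}^{N}\binom Nk(b_k+b_{k+1})=\frac12\sum_{k=0}^n\binom nk b_k=0,$$
by (1).

A map from the boundary of a compact connected oriented surface to $\mathbb C\setminus\{0\}$ extends over the surface if its total winding number is zero. This is Hopf's extension theorem. So there is a continuous map
$$G:T\to\mathbb C\setminus\{0\}$$
that equals $D$ outside a compact set.

**Step 4: the correction depends only on $\Phi_\alpha(\tau)$.** Choose $\kappa\in\mathbb C$ such that $D+\kappa$ has no zero on the finite set $\Omega$. Multiply $G$ by $e^\xi$, where $\xi:T\to\mathbb C$ is continuous, has compact support, and takes suitable values on $\Omega$. In this way we arrange that
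$$G-D=\kappa\quad\text{on }\Omega.$$
The map $G$ still has no zeros, and $G-D$ still has compact support. Let $M=\max|G-D|$, and enlarge $r$ so that $|D|>M$ outside $T_r$.

The map $\mathcal A\times T_r\to\mathbb C^2$, $(\alpha,\tau)\mapsto\Phi_\alpha(\tau)$, has compact domain, so it is a quotient map onto its image. The function $(\alpha,\tau)\mapsto G(\tau)-D(\tau)$ is constant on its fibres: if $\Phi_\alpha(\tau)=\Phi_{\alpha'}(\tau')$, then either $\tau=\tau'$ or both points lie in $\Omega$. By Tietze's theorem there is a continuous $E:\mathbb C^2\to\mathbb C$ with $|E|\le M$ and
$$E(\Phi_\alpha(\tau))=G(\tau)-D(\tau)\qquad(\alpha\in\mathcal A,\ \tau\in T_r).$$
Then
$$D(\tau)+E(\Phi_\alpha(\tau))\ne0\qquad(\alpha\in\mathcal A,\ \tau\in T). \tag{4}$$
Indeed, the left side equals $G(\tau)$ on $T_r$, and $|D|>M$ elsewhere.

Define
$$h_j(y)=\bigl(\psi_j^{-1}(y)\bigr)^2+j\quad(j\le N),\qquad h_n(y,z)=h(y)+E(y,z).$$
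Suppose that the equations in (b) had a solution, with common value $v$. Then $\tau=(v,\psi_1^{-1}(y_1),\dots,\psi_N^{-1}(y_N))$ would lie on $T$, with $y_j=y_j(\tau)$ for all $j\le n$. The last equation would contradict (4). This proves (b).

**Step 5: rescaling.** Since $\zeta_\alpha$ is real-linear, property (b) also holds for the maps $\varepsilon^2h_j(y/\varepsilon)$ and $\varepsilon^2h_n(y/\varepsilon,z/\varepsilon)$, for every $\varepsilon>0$. These maps equal
$$h\bigl(\varepsilon\Theta_j^{-1}(y/\varepsilon)\bigr)+\varepsilon^2j\qquad\text{and}\qquad h(y)+\varepsilon^2E(y/\varepsilon,z/\varepsilon).$$
Both $\Theta_j^{-1}-\mathrm{id}$ and $E$ are bounded, so (a) holds for small $\varepsilon$. ∎

## 3. Passing to a single function of a piece

The next lemma glues the maps $h_j$ into one function. Its hypotheses say that, near the solutions of an additive problem, each piece determines its own label and one piece determines a partial sum.

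**Lemma 6.** *Let $V$ be a metric space, and let $X\subset V^n$ be compact and invariant under reordering. Let $c:V\to\mathbb C$ be continuous, with $\sum_jc(P_j)=0$ for all $(P_1,\dots,P_n)\in X$. Put*
$$Z=\{(P_1,\dots,P_n)\in X:c(P_1)=\dots=c(P_n)=0\}.$$
*Suppose that there are pairwise disjoint open sets $U_1,\dots,U_n\subset V$ and a continuous map $z:U_n\to\mathbb C$ such that:*

*(i) every member of $Z$ can be reordered to lie in $Z_0=Z\cap(U_1\times\dots\times U_n)$;*

*(ii) for every $(P_1,\dots,P_n)$ in some neighbourhood of $Z_0$ in $X$, there is $\alpha\in\mathcal A$ with $z(P_n)=\zeta_\alpha(c(P_1),\dots,c(P_N))$.*

*Then there is a continuous $f:V\to\mathbb C$ that is equalized by no member of $X$, and that equals $h\circ c$ outside $\bigcup_jU_j$.*

*Proof.* The reorderings of $U_1\times\dots\times U_n$ are disjoint open sets covering the compact set $Z$. Hence $Z_0$ is compact. Choose continuous functions $\chi_j:V\to[0,1]$ such that $\chi_j$ has support in $U_j$ and equals $1$ near the $j$th projection of $Z_0$.

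Choose an open neighbourhood $O_0$ of $Z_0$ in $X$ on which (ii) holds and $\chi_j(P_j)=1$ for all $j$. Let $O\supset Z$ be the union of its reorderings.

By (2), no member of the compact set $X\setminus O$ equalizes $h\circ c$. So there is $\eta>0$ such that
$$\max_{j,k}|h(c(P_j))-h(c(P_k))|\ge3\eta\quad\text{on }X\setminus O. \tag{5}$$
Let $R>0$ bound $|c|$ on all entries of members of $X$, and apply Proposition 5 with this $R$ and $\eta$. Put $F_j=h_j\circ c$ for $j\le N$, and $F_n(P)=h_n(c(P),z(P))$ for $P\in U_n$. Define
$$f=h\circ c+\sum_{j=1}^n\chi_j\,(F_j-h\circ c),$$
where the $j$th summand is zero outside $U_j$.

The function $f$ is continuous, and it differs from $h\circ c$ by less than $\eta$ on all entries of members of $X$. By (5), no member of $X\setminus O$ equalizes $f$. On $O_0$ we have $f(P_j)=F_j(P_j)$ for all $j$. By (ii) and Proposition 5(b), no member of $O_0$, and hence no member of $O$, equalizes $f$. ∎

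## 4. Convex partitions: proof of Theorem 1

We use three standard facts.

* Two pieces of a convex partition are separated by a hyperplane, which contains their intersection.
* For a finite Borel measure $\nu$, the function $P\mapsto\nu(P)$ is upper semicontinuous on compact sets in the Hausdorff metric.
* If $K^k\to K$ in $\mathcal K^d$, then any sequence of convex $n$-partitions of the bodies $K^k$ has a subsequence converging to a tuple of compact convex sets, by Blaschke's selection theorem. If these sets have nonempty interiors, they form a convex partition of $K$.

In particular, the convex $n$-partitions of $K$ that equalize a given mass form a compact set.

### 4.1. Measures that force an order on the pieces

We use affine coordinates $(x,t,s)\in\mathbb R^{d-2}\times\mathbb R\times\mathbb R$, to be chosen later. Let $\Delta\subset\mathbb R^{d-2}$ be a simplex with vertices $w_1,\dots,w_{d-1}$, and put
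$$Q=\Delta\times[0,n]\times\{0\},\qquad I_a=\{w_a\}\times[0,n]\times\{0\}.$$

A *$\delta$-system* in a body $K$ is a family of Borel measures $\nu_1,\dots,\nu_{d-1}$ supported in $K$ such that each $\nu_a$:

* vanishes on every hyperplane;
* is supported in $\{|x-w_a|\le\delta,\ 0\le t\le n,\ |s|\le\delta\}$;
* projects under $t$ to Lebesgue measure on $[0,n]$.

A convex $n$-partition of $K$ equalizes $\nu_a$ exactly when every piece has $\nu_a$-measure $1$. Let $S$ be the union of the supports of the $\nu_a$. We call a partition *layered* if, after reordering,
$$P_j\cap S\subset\{j-\tfrac54<t<j+\tfrac14\}\qquad(j=1,\dots,n). \tag{6}$$

**Lemma 7.** *Let $K^k\to K$ in $\mathcal K^d$, with $Q\subset K$. Let $(\nu_a^k)$ be a $\delta_k$-system in $K^k$, where $\delta_k\to0$, and let $(P_j^k)$ be a convex $n$-partition of $K^k$ equalizing all the $\nu_a^k$. Suppose that these partitions converge to a convex partition $(P_j)$ of $K$ in which no piece is contained in $\{s\le0\}$. Then $(P_j^k)$ is layered for all large $k$.*

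*Proof.* The measures $\nu_a^k$ converge weakly to the measure $dt$ on $I_a$. Every closed neighbourhood of $P_j$ eventually contains $P_j^k$, and so has limit measure at least $1$. Hence $P_j\cap I_a$ is a segment of $t$-length at least $1$.

Let $g_j$ and $\ell_j$ be the affine functions on $\Delta$ whose values at $w_a$ are the lower endpoint and the length of this segment. Then $\ell_j\ge1$, and by convexity
$$\{(x,t,0):x\in\Delta,\ g_j(x)\le t\le g_j(x)+\ell_j(x)\}\subset P_j\cap Q.$$

No two pieces overlap in a subset of $Q$ of positive $(d-1)$-dimensional measure. Otherwise the hyperplane separating them would be $\{s=0\}$, and one of them would lie in $\{s\le0\}$.

For almost every $x\in\Delta$, the $n$ intervals $[g_j(x),g_j(x)+\ell_j(x)]\subset[0,n]$ therefore have disjoint interiors. Each has length at least $1$, so they are $[0,1],\dots,[n-1,n]$ in some order. By continuity, $\ell_j\equiv1$ and each $g_j$ is constant. After reordering,
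$$P_j\cap I_a=\{w_a\}\times[j-1,j]\times\{0\}\qquad\text{for all }j,a.$$

If (6) failed for infinitely many $k$, then points violating it would accumulate at a point of some $P_j\cap I_a$ with $t\notin[j-1,j]$. This is impossible. ∎

**Lemma 8.** *Let $d\ge3$, and let $(\nu_a)$ be a $\delta$-system in $K$. Let $X_0$ be a compact set of convex $n$-partitions of $K$, invariant under reordering, and let $V$ be the compact set of their pieces. Suppose that every member of $X_0$ equalizing all the $\nu_a$ is layered.*

*Then each $\nu_a$ is continuous on $V$, and there is a continuous $f:V\to\mathbb C$ such that no member of $X_0$ equalizes all of $f,\nu_3,\dots,\nu_{d-1}$. Moreover, $f$ is constant on $\{P\in V:\nu_1(P)=\nu_2(P)=0\}$.*

*Proof.* Let $\nu$ be any finite measure on $K$ that vanishes on hyperplanes. The functions $\nu(P_1),\dots,\nu(P_n)$ on $X_0$ are upper semicontinuous and have constant sum, so they are continuous. The first projection $X_0\to V$ is a quotient map. Hence $\nu$ is continuous on $V$.

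Let $X\subset X_0$ consist of the partitions equalizing $\nu_3,\dots,\nu_{d-1}$, so that $X=X_0$ if $d=3$. Put
$$c(P)=(\nu_1(P)-1)+\mathrm i\,(\nu_2(P)-1).$$
The values of $c$ sum to zero on each partition, and the set $Z$ of Lemma 6 consists of layered partitions. Define
$$U_j=\bigl\{P\in V:\nu_1(P)>\tfrac12,\ \ P\cap S\subset\{j-\tfrac54<t<j+\tfrac14\}\bigr\}.$$
These sets are open, since the second condition says that $P$ misses a fixed compact set. They are pairwise disjoint, since two of the $t$-intervals overlap in length at most $\frac12$. Every member of $Z$ can be reordered to lie in $U_1\times\dots\times U_n$.

Consider any partition in $X\cap(U_1\times\dots\times U_n)$. The set $S\cap\{t\le\frac32\}$ contains $P_1\cap S$ and misses $P_3,\dots,P_n$. Therefore
$$\nu_a(P_1)+\nu_a(P_2\cap\{t\le\tfrac32\})=\tfrac32.$$
It follows that $z(P_2)=c(P_1)$, where
$$z(P)=\bigl(\tfrac12-\nu_1(P\cap\{t\le\tfrac32\})\bigr)+\mathrm i\,\bigl(\tfrac12-\nu_2(P\cap\{t\le\tfrac32\})\bigr).$$
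The function $z$ is continuous by the first paragraph.

After interchanging the labels $2$ and $n$, the hypotheses of Lemma 6 hold with $J=J'=\{1\}$. That lemma provides $f$. A piece with $\nu_1(P)=\nu_2(P)=0$ lies in no $U_j$, so $f(P)=h(-1-\mathrm i)$. ∎

### 4.2. Proof of Theorem 1

Choose a hyperplane that meets the interior of $K$ and cuts off a part of $\mu$-measure less than $1/n$. We can then choose the affine coordinates so that
$$Q\subset\operatorname{int}K,\qquad \mu(\{s\le0\})<1/n.$$
Let $X_0$ be the compact set of convex $n$-partitions of $K$ that equalize $\mu$. No piece of such a partition lies in $\{s\le0\}$.

For small $\delta>0$, the uniform measures $\nu_a$ of total measure $n$ on the tubes
$$\{|x-w_a|\le\delta,\ 0\le t\le n,\ |s|\le\delta\}$$
form a $\delta$-system in $K$. If $\delta$ is small enough, every member of $X_0$ equalizing them is layered. Otherwise, a convergent sequence of exceptions with $\delta\to0$ would contradict Lemma 7.

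Take $f$ from Lemma 8, and extend it from the compact set $V$ to $\mathcal K^d$ by Tietze's theorem. No convex $n$-partition of $K$ equalizes the masses $\mu,\nu_3/n,\dots,\nu_{d-1}/n$ together with $\operatorname{Re}f$ and $\operatorname{Im}f$. ∎

## 5. Invariant functions: proof of Theorem 2

**Openness.** Suppose that given continuous functions are equalized by equal-volume partitions of bodies $K^k\to K$. A subsequence of these partitions converges to an equal-volume partition of $K$ that equalizes the same functions. Hence functions that give a counterexample for $K$ do so for all nearby bodies.

**Density.** We place the measures on the boundary of a body whose boundary patches determine their own position.

Polytopes whose distances between vertices are all distinct are dense in $\mathcal K^d$, and they have no nontrivial isometric symmetry. Fix such a polytope $K_0=\{l_1\le0,\dots,l_q\le0\}$, where the $l_j$ are affine functions. Put
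$$H_k=\sum_{j=1}^q e^{kl_j},\qquad K^k=\{H_k\le1\}\subset K_0.$$
Every compact subset of $\operatorname{int}K_0$ eventually lies in $\{H_k<1\}$, so $K^k\to K_0$. For large $k$, the set $K^k$ is a convex body whose boundary is a connected real-analytic hypersurface.

An analytic function on $\partial K^k$ that is not identically zero vanishes on a set of surface measure zero. In particular, hyperplanes meet $\partial K^k$ in null sets. We claim that for large $k$:

> $(*)$ If $g$ is an isometry and $\partial K^k\cap g^{-1}(\partial K^k)$ has positive surface measure, then $g=\mathrm{id}$.

Indeed, for such a $g$ the analytic function $H_k\circ g-1$ vanishes on all of $\partial K^k$. Thus $gK^k\subset K^k$, and equality of volumes gives $gK^k=K^k$. If $g\ne\mathrm{id}$, its linear part is not the identity, so the linear part of some power of $g$ has an eigenvalue with nonpositive real part. If this happened for infinitely many $k$, a subsequence of these powers would converge to a nontrivial symmetry of $K_0$. This proves $(*)$.

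Choose affine coordinates in which $K_0\subset\{s\ge0\}$ and $Q$ lies in the relative interior of a facet of $K_0$. For each small $\delta>0$ and all large $k$, the lower boundary of $K^k$ over
$$\{(x,t):|x-w_a|\le\delta,\ 0\le t\le n\}$$
is a smooth graph with $0\le s\le\delta$. Lift the uniform measure of total measure $n$ to this graph. Letting $\delta_k\to0$ slowly enough, we obtain $\delta_k$-systems in $K^k$ that are absolutely continuous with respect to surface measure on $\partial K^k$.

Limits of equal-volume partitions of the $K^k$ are equal-volume partitions of $K_0$, and these have no piece in $\{s\le0\}$. By Lemma 7, for large $k$ every equal-volume partition of $K^k$ that equalizes its system is layered. Fix such a $k$ for which $(*)$ also holds, and write $K=K^k$. Apply Lemma 8 to the set $X_0$ of all equal-volume convex $n$-partitions of $K$. It gives a continuous map
$$\varphi=(\operatorname{Re}f,\operatorname{Im}f,\nu_3,\dots,\nu_{d-1}):V\to\mathbb R^{d-1}$$
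that no member of $X_0$ equalizes.

We show that $\varphi$ agrees on congruent members of $V$. Let $P\ne P'$ in $V$, with $gP=P'$ for an isometry $g$. The boundary of $P'$ lies in the union of $\partial K$ and finitely many separating hyperplanes. Since $g(P\cap\partial K)\subset\partial P'$, the set $P\cap\partial K$ lies in $\partial K\cap g^{-1}(\partial K)$ up to a null set. By $(*)$, it is null. The same holds for $P'\cap\partial K$. All the $\nu_a$ therefore vanish on both pieces, and the last assertion of Lemma 8 gives $\varphi(P)=\varphi(P')$.

The congruence classes of convex bodies form a metric space under $\min_g d_H(gP,P')$, where $d_H$ is the Hausdorff distance. Since $V$ is compact, $\varphi$ descends to a continuous map on the compact image of $V$ in this space. Extend it by Tietze's theorem and pull it back to $\mathcal K^d$. This gives the required invariant functions for $K$, which can be taken arbitrarily close to $K_0$. ∎

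## 6. Necklaces: proof of Theorem 3

Divide $[0,mn]$ into consecutive intervals
$$A,\ B_2,\ B_1,\ B_3,\ \dots,\ B_m,$$
in this order, with $|A|=\frac34$, $|B_1|=n-\frac34$, and $|B_a|=n$ for $a\ge2$. Let $\nu_1$ be length on $A\cup B_1$, and let $\nu_a$ be length on $B_a$ for $a\ge2$. Each $\nu_a$ has total measure $n$.

Let $V$ be the metric space of measurable subsets of $[0,mn]$ modulo null sets. Let $X\subset V^n$ consist of the divisions with at most $m(n-1)$ cuts that equalize $\nu_3,\dots,\nu_m$. It is compact, being closed in a continuous image of finitely many simplices. Put $c=(\nu_1-1)+\mathrm i(\nu_2-1)$. We verify the hypotheses of Lemma 6.

**The set $Z$.** In a division belonging to $Z$, every thief receives $\nu_a$-measure $1$ for every $a$. Since $|B_a|>n-1$, every thief owns a part of $B_a$ of positive length. Hence there are exactly $n-1$ cuts in the interior of each $B_a$, and there are no other cuts. Each thief owns exactly one interval of each $B_a$.

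Give the owner of $A$ the label $0$. This thief also owns the first interval of $B_2$, and an interval of length $\frac14$ in $B_1$. The other thieves own unit intervals in $B_1$. Label them $1,\dots,n-1$ in the order of these intervals. The last interval of $B_2$ and the first interval of $B_1$ have the same owner. This owner is not thief $0$, so it is thief $1$.

The set $Z$ is finite, since all the interval lengths are determined. Measured from the left end of $B_1$, the interval of thief $j\ge1$ is either $[j-1,j]$ or $[j-\frac34,j+\frac14]$. Hence a share occurring in $Z$ determines its label. Take pairwise disjoint open balls in $V$ around the finitely many shares that occur, and let $U_j$ be the union of the balls whose centres have label $j$. This gives (i), with labels $0,\dots,n-1$. Thief $2$ will play the role of the label $n$ in Lemma 6.

**The partial sum.** Fix a division in $Z$. Let $J$ and $J'$ be the sets of thieves whose intervals precede that of thief $2$ in $B_1$ and in $B_2$, respectively. Then
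$$1\in J,\qquad 3\notin J,\qquad 0\in J',\qquad 1\notin J'.$$
So $J$ and $J'$ are nonempty proper subsets of the set of the other $n-1$ thieves.

The owner changes at each of the $m(n-1)$ cuts. A sufficiently close division $(P_j)\in X$ therefore has one cut near each of these cuts, no other cuts, and the same sequence of owners. The left endpoints of the intervals of thief $2$ in $B_1$ and $B_2$ are displaced, respectively, by
$$\sum_{j\in J}\operatorname{Re}c(P_j)\qquad\text{and}\qquad\sum_{j\in J'}\operatorname{Im}c(P_j).$$

Let $W_1$ and $W_2$ be the intervals of radius $\frac18$ centred at the two original endpoints. They depend only on the original share of thief $2$. On the ball around that share, define
$$z(P)=\bigl(\tfrac18-|P\cap W_1|\bigr)+\mathrm i\,\bigl(\tfrac18-|P\cap W_2|\bigr).$$
This defines a continuous function on $U_2$. For divisions close enough to $Z$, the real and imaginary parts of $z(P_2)$ are the two displacements. This proves (ii).

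Lemma 6 now gives $f$. After subtracting the constant $f(\emptyset)$, the valuations $\operatorname{Re}f,\operatorname{Im}f,\nu_3,\dots,\nu_m$ are as required.

**Monotonicity.** If $m\ge3$, replace $\nu_3$ by total length $\nu_1+\dots+\nu_m$ in the definition of $X$. The set $Z$ is unchanged, so the same proof applies.

Since $X$ is compact, the conclusion persists under uniformly small changes of $f$ on the compact set of shares occurring in $X$. We may therefore replace $\operatorname{Re}f$ and $\operatorname{Im}f$ by Lipschitz functions on $V$, normalized to vanish on $\emptyset$. Adding a large multiple of length makes both functions monotone. This creates no equalizing division, since length is one of the valuations to be equalized. ∎

## 7. Remaining questions

Our functions are constructed for the purpose. The results do not decide particular natural cases, such as volume, surface area and mean width for six pieces in $\mathbb R^3$.

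For $d\ge3$ and $n$ not a prime power, the largest number of arbitrary continuous functions that can always be equalized together with volume is at least $1$ by [AAK], and at most $d-2$ by Theorem 1. It is therefore exactly $1$ for $d=3$. We do not know its value for $d\ge4$.
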